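\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Mat}{\mathbb{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\CAT}{\operatorname{CAT}}

\title{Hyperbolic groups with spectral gaps\\ for the higher cohomological Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $d\geqslant 2$ we construct a torsion-free hyperbolic group $\Gamma$ of
cohomological dimension $d$ whose cohomology with arbitrary unitary coefficients
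vanishes in degrees $1,\dots,d-1$. The spectral gaps of the corresponding Laplacians
are certified by explicit sums of hermitian squares over $\RR\Gamma$. The groups come
from coset complexes of finite $p$-groups defined by rooted trees. These complexes are
high-dimensional expanders without short induced cycles.
\end{abstract}

\section{Main results}

Kazhdan's property $(T)$ can be expressed cohomologically, as the vanishing of
$H^1(\Gamma,\pi)$ for all unitary representations $\pi$, and algebraically, as the
existence of a certain sum of squares in the group ring \cite{Ozawa}. Both descriptions
make sense in higher degrees. A group $\Gamma$ has \emph{property $[T_k]$} if
$H^j(\Gamma,\pi)=0$ for all $1\leqslant j\leqslant k$ and all unitary $\pi$
\cite{DGLT,BS1}. If $\Gamma$ has a finite classifying complex with $n_j$ cells of
dimension $j$, then the coboundary maps are matrices $\delta_j$ over $\ZZ\Gamma$, and
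the cohomological Laplacian is
\[
 \Delta_j=\delta_j^*\delta_j+\delta_{j-1}\delta_{j-1}^*\in\Mat_{n_j}(\RR\Gamma).
\]
Bader and Nowak \cite{BN} showed that $\Delta_j-\lambda\Id$ is a sum of squares for some
$\lambda>0$ exactly when $H^j(\Gamma,\pi)$ vanishes and $H^{j+1}(\Gamma,\pi)$ is reduced
for all unitary $\pi$. Kaluba, Mizerka and Nowak \cite{KMN} found such a decomposition
for $\operatorname{SL}_3(\ZZ)$ in degree $1$.

Hyperbolic groups with property $(T)$ are plentiful \cite{Zuk,CCKW}. In higher degrees
the known vanishing theorems concern mostly lattices in simple groups over local fields
\cite{Garland,BS1} and groups acting on buildings \cite{DJ,Marchionna}, and their range
grows with the rank. This leaves open whether vanishing in a long range of degrees is
compatible with negative curvature. We show that it is.

\begin{theorem}\label{theorem:main}
For every $d\geqslant 2$ there is a finite aspherical simplicial complex $X$ of dimension
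$d$ whose fundamental group $\Gamma$ is torsion-free, hyperbolic and of cohomological
dimension $d$, and such that
\[
 \Delta_k-\lambda\Id\ \text{ is a sum of squares in }\Mat_{n_k}(\RR\Gamma)
 \qquad\text{for }1\leqslant k\leqslant d-1
\]
and some $\lambda>0$.

In particular, $\Gamma$ has property $[T_{d-1}]$. Thus infinite hyperbolic groups with
property $[T_k]$ exist for every $k$.

For any prime $p\geqslant(6d)^{32}$ one can choose $X$ so that $\lambda=p/2$. For all
sufficiently large $p$ one can also arrange that $X$ is locally $\CAT(-1)$.
\end{theorem}

As far as we know, infinite hyperbolic groups with property $[T_k]$ were previously
available only for $k\leqslant3$. The value $k=3$ is attained by cocompact lattices in
$F_4^{(-20)}$, which have virtual cohomological dimension $16$, see \cite{BS2}. Buildings
with a compact hyperbolic simplex as a chamber cannot give large $k$, because such Coxeter
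simplices exist only up to dimension $4$.

The range of degrees in \cref{theorem:main} cannot be extended for our groups, as
$H^d(\Gamma,\RR)\neq0$. By Shapiro's lemma, every subgroup of finite index in $\Gamma$ has
its rational cohomology concentrated in degrees $0$ and $d$. For $d\geqslant3$ the group
$\Gamma$ is Frobenius stable, by \cite[Theorem 1.2]{DGLT}.

The construction also has a purely combinatorial consequence. For a finite regular graph
$Y$ let $\mu(Y)$ be the second largest eigenvalue of its normalized adjacency operator.

\begin{theorem}\label{theorem:expanders}
Let $d\geqslant2$, $m\geqslant6$ and $\varepsilon>0$. There is an infinite family of finite
pure $d$-dimensional flag complexes of uniformly bounded degree with the following
properties. None of them has an induced cycle of length between $4$ and $m$. The
$1$-skeleton $Y$ of each complex, and of each of its links of positive dimension, is
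connected and regular with $\mu(Y)\leqslant\varepsilon$.
\end{theorem}

By contrast, in dimension at least $3$ the Ramanujan complexes \cite{LSV} and the coset
complexes of Kaufman and Oppenheim \cite{KO} have complete bipartite graphs among their
links, and hence contain induced $4$-cycles.

Our proof combines two local criteria. Expansion of links gives vanishing of cohomology by
Garland's method \cite{Garland,BSw}. Absence of short induced cycles in links gives
hyperbolicity, by the work of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}. Complexes
satisfying the second condition were constructed in all dimensions in \cite{JS,Haglund};
see also \cite{ABJLMS} for a version with $p$-groups and retractions, and \cite{Otto} for
related finite groups without short cycles of cosets. The difficulty is to satisfy both
conditions at once. In dimension $2$ this can be done with triangles of $p$-groups
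\cite{CCKW}. In general we construct finite $p$-groups whose coset complexes have no short
induced cycles and whose \emph{nilpotency class is bounded independently of $p$}. The
bound on the class forces expansion once $p$ is large. The coordinates on these groups are
indexed by labelled rooted trees, and a short cycle is excluded by grafting together one
tree for each of its vertices.

In \cref{section:trees} we define the $p$-groups and carry out the grafting argument.
\Cref{section:complexes} is devoted to their coset complexes and to hyperbolicity. In
\cref{section:SoS} we estimate the spectra of the links and obtain the sums of squares.
Both theorems then follow from \cref{proposition:links} and \cref{corollary:SoS}.

\section{Rooted trees and finite $p$-groups}\label{section:trees}

Fix integers $d\geqslant2$, $m\geqslant6$ and $N\geqslant m^d$, and a prime $p$. Put
$I=\{0,\dots,d\}$ and
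\[
 c_s=m^{s-1}\quad(1\leqslant s\leqslant d),\qquad c_{d+1}=N .
\]
Then $c_1=1$ and $c_s\geqslant m\,c_{s-1}$ for $2\leqslant s\leqslant d+1$. For
\cref{theorem:main} one may take $N=m^d$.

By a \emph{tree} we mean a finite non-empty tree $T$ in which every vertex $v$ has a label
$\ell(v)\in I$. We write $|T|$ for the number of vertices and $\ell(T)$ for the set of
labels occurring in $T$. A \emph{subtree} is a non-empty connected subgraph. A subtree of a
rooted tree is rooted at its vertex closest to the root.

\begin{definition}
A tree $T$ is \emph{admissible} if $|S|\leqslant c_{|\ell(S)|}$ for every subtree $S$ of
$T$. We denote by $\mathcal T$ the finite set of isomorphism classes of admissible rooted
trees.
\end{definition}

Admissibility passes to subtrees and does not depend on the root. Since $c_1=1$, adjacent
vertices of an admissible tree have different labels.

Consider words in the letters $x_i(t)$, where $i\in I$ and $t\in\FF_p$. The \emph{value}
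of $T\in\mathcal T$ on a word $w=x_{i_1}(t_1)\cdots x_{i_n}(t_n)$ is
\begin{equation}\label{eqn:value}
 T(w)=\sum_\sigma\prod_{v\in T}t_{\sigma(v)}\in\FF_p .
\end{equation}
The sum is over all maps $\sigma$ from the vertices of $T$ to $\{1,\dots,n\}$ such that
$i_{\sigma(v)}=\ell(v)$ for all $v$, and $\sigma(u)<\sigma(v)$ whenever $u$ is a child of
$v$. Every tree has value $0$ on the empty word. For example, a single vertex labelled $i$
gives the exponent sum of $x_i$, and paths rooted at an endpoint give coefficients of a
Magnus expansion.

Let $w_1,\dots,w_L$ be words. Sorting the maps $\sigma$ according to the factor into which
each vertex is sent, we obtain
\begin{equation}\label{eqn:product}
 T(w_1\cdots w_L)=\sum_\tau\ \prod_{j=1}^L\ \prod_{S}S(w_j).
\end{equation}
Here $\tau$ ranges over the maps from the vertices of $T$ to $\{1,\dots,L\}$ with
$\tau(u)\leqslant\tau(v)$ whenever $u$ is a child of $v$, and $S$ ranges over the connected
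components of $\tau^{-1}(j)$. This is the composition law of the Butcher group
\cite{Butcher,CK}.

Call two words equivalent if every $T\in\mathcal T$ takes the same value on them. By
\eqref{eqn:product} this relation is compatible with concatenation. The word $x_i(0)$ is
equivalent to the empty word. Also $x_i(s)x_i(t)$ is equivalent to $x_i(s+t)$, because the
only admissible tree with all labels equal to $i$ is a single vertex. Therefore the
equivalence classes form a finite group $G$. Each $T\in\mathcal T$ is a function on $G$,
and these functions separate points. For $J\subseteq I$ and $i\in I$ we put
\[
 G_J=\langle x_j(t)\colon j\in J,\ t\in\FF_p\rangle,\qquad H_i=G_{I\setminus\{i\}} .
\]

\begin{lemma}\label{lemma:basic}
\begin{enumerate}
\item Deleting the letters $x_i(t)$ defines a retraction $r_i\colon G\to H_i$. These
retractions commute, and $r_i(G_J)=G_{J\setminus\{i\}}$. Moreover, $T(r_i(g))$ equals $0$
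if $i\in\ell(T)$ and equals $T(g)$ otherwise.
\item An element $g$ lies in $G_J$ if and only if $T(g)=0$ for all $T\in\mathcal T$ with
$\ell(T)\not\subseteq J$. In particular, $G_J\cap G_K=G_{J\cap K}$.
\item The order of $G_J$ depends only on $|J|$, and $G_{\{i\}}$ has order $p$.
\item For $J\neq\emptyset$ the group $G_J$ is a $p$-group of nilpotency class at most
$c_{|J|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula in (1) holds for words by \eqref{eqn:value}. It shows that $r_i$ is well
defined on $G$, and the rest of (1) follows. The condition in (2) is clearly necessary. If
it holds, then $g$ is fixed by $r_i$ for all $i\notin J$, so $g\in G_J$. Permutations of
the labels induce automorphisms of $G$, and the single vertex labelled $i$ takes the value
$t$ on $x_i(t)$. This gives (3).

For (4) let $G(s)$ be the set of all $g$ with $T(g)=0$ whenever $|T|<s$. If $g\in G(s)$,
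$h\in G$ and $|T|\leqslant s$, then by \eqref{eqn:product}
\[
 T(gh)=T(g)+T(h)=T(hg).
\]
Also by \eqref{eqn:product}, having the same values on all trees with fewer than $s$
vertices is a congruence on $G$, and $G(s)$ is its kernel. Hence
$G=G(1)\supseteq G(2)\supseteq\cdots$ is a central series whose quotients embed in vector
spaces over $\FF_p$. Admissible trees with labels in $J$ have at most $c_{|J|}$ vertices,
so $G_J\cap G(c_{|J|}+1)$ is trivial by (2).
\end{proof}

\subsection{Double cosets and grafting}

The advantage of trees over paths is that the root can be moved to any vertex. Let
$T\in\mathcal T$, and let $T'$ be the same tree with the root moved along an edge $e$. Let
$A$ and $B$ be the components of $T\setminus e$, rooted at the endpoints of $e$. These
endpoints have different labels, so no map $\sigma$ in \eqref{eqn:value} sends them to the
same position. Distinguishing which of them comes first gives
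\begin{equation}\label{eqn:rerooting}
 T(g)+T'(g)=A(g)B(g).
\end{equation}
A relation of this kind underlies the graph model for Lie coalgebras in \cite{SW}.

\begin{lemma}\label{lemma:witness}
Let $a,b\in I$, possibly equal, and let $g\in G\setminus H_aH_b$. Then there is
$T\in\mathcal T$ with $T(g)\neq0$ which has a vertex labelled $a$ and whose root is
labelled $b$.
\end{lemma}

\begin{proof}
Put $h=r_a(g)^{-1}g$. Since $g\notin H_aH_b$, we have $h\notin H_b$. By
\cref{lemma:basic}(2) there is $T\in\mathcal T$ with $b\in\ell(T)$ and $T(h)\neq0$. Choose
such a tree with the fewest vertices. If we remove an edge, then one of the two components
contains the label $b$, and so vanishes on $h$. By \eqref{eqn:rerooting}, moving the root
changes $T(h)$ only by a sign. We may therefore assume that the root is labelled $b$.

Apply \eqref{eqn:product} to $g=r_a(g)\,h$. The set $\tau^{-1}(2)$ is either empty or a
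subtree containing the root. By minimality every proper subtree containing the root
vanishes on $h$. Thus
\[
 T(g)=T(r_a(g))+T(h)\neq T(r_a(g)).
\]
By \cref{lemma:basic}(1) this forces $a\in\ell(T)$ and $T(r_a(g))=0$. Hence $T(g)\neq0$.
\end{proof}

The next proposition is the central step of the paper.

\begin{proposition}\label{proposition:grafting}
Let $1\leqslant L\leqslant m$ and $i_0,\dots,i_{L+1}\in I$. Suppose that
\[
 h_j\in H_{i_j}\quad\text{and}\quad h_j\notin H_{i_{j-1}}H_{i_{j+1}}
 \qquad\text{for }1\leqslant j\leqslant L .
\]
Then $h_1\cdots h_L\neq1$.
\end{proposition}

\begin{proof}
By \cref{lemma:witness}, for each $j$ there is $T_j\in\mathcal T$ with $T_j(h_j)\neq0$
which has a vertex $b_j$ labelled $i_{j-1}$ and whose root $u_j$ is labelled $i_{j+1}$. We
allow $b_j=u_j$. Choose $T_j$ with the fewest vertices. Then:
\begin{itemize}
\item[(a)] the label $i_j$ does not occur in $T_j$, since $h_j\in H_{i_j}$;
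\item[(b)] $S(h_j)=0$ for every proper subtree $S$ of $T_j$ containing $b_j$ and $u_j$.
\end{itemize}
Form a tree $T$ with root $u_L$ from the disjoint union of the $T_j$ by making $u_j$ a
child of $b_{j+1}$ for $1\leqslant j<L$. The vertices outside $T_j$ that are adjacent to
$T_j$ are $u_{j-1}$ and $b_{j+1}$, when these exist. \emph{Both are labelled $i_j$.}

We first check that $T$ is admissible. Let $S$ be a subtree of $T$ and put $s=|\ell(S)|$.
If $S$ lies in a single $T_j$, there is nothing to prove. Otherwise, whenever $S$ meets
$T_j$ it contains $u_{j-1}$ or $b_{j+1}$, so $i_j\in\ell(S)$. By (a), the subtree
$S\cap T_j$ of $T_j$ then has at most $s-1$ different labels. Therefore
\[
 |S|\leqslant L\,c_{s-1}\leqslant m\,c_{s-1}\leqslant c_s .
\]

We now compute $T(h_1\cdots h_L)$ by \eqref{eqn:product}. Let $\tau$ be a map giving a
non-zero term. As $h_j\in H_{i_j}$, no vertex labelled $i_j$ is mapped to $j$. In
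particular,
\[
 \tau(b_{j+1})\neq j\quad(j<L),\qquad \tau(u_{j-1})\neq j\quad(j>1).
\]
The vertices $b_1,u_1,b_2,u_2,\dots,b_L,u_L$ lie in this order on a path leading to the
root, and $\tau$ is non-decreasing along this path. Starting from $\tau(b_1)\geqslant1$,
induction on $j$ gives $\tau(b_j)\geqslant j$. Starting from $\tau(u_L)\leqslant L$,
descending induction gives $\tau(u_j)\leqslant j$. So $\tau$ equals $j$ on the path from
$b_j$ to $u_j$.

Let $S$ be the component of $\tau^{-1}(j)$ containing this path. It contains neither
$u_{j-1}$ nor $b_{j+1}$, so $S\subseteq T_j$. Since $S(h_j)\neq0$, (b) gives $S=T_j$. Thus
the only map that contributes is the one equal to $j$ on $T_j$ for every $j$, and
\[
 T(h_1\cdots h_L)=\prod_{j=1}^LT_j(h_j)\neq0=T(1).\qedhere
\]
\end{proof}

\section{The coset complexes}\label{section:complexes}

For non-empty $J\subseteq I$ let $X_J$ be the following simplicial complex. Its vertices of
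\emph{type} $j\in J$ are the cosets $gG_{J\setminus\{j\}}$ with $g\in G_J$. A set of
vertices spans a simplex if the cosets have a common element. We put $X=X_I$.

The vertices of a simplex have distinct types. By \cref{lemma:basic}(2), the simplices with
set of types $K$ correspond to the cosets of $G_{J\setminus K}$ in $G_J$. Thus $X_J$ is pure
of dimension $|J|-1$, and its top simplices correspond to the elements of $G_J$. For
$K\subsetneq J$, intersecting cosets with $G_{J\setminus K}$ identifies the link of the
simplex $G_{J\setminus K}$ with $X_{J\setminus K}$. By translation,
\begin{equation}\label{eqn:links}
 \text{the link in $X_J$ of any simplex of type $K$ is isomorphic to $X_{J\setminus K}$.}
\end{equation}
If $|J|\geqslant2$, then the subgroups $G_{J\setminus\{j\}}$ generate $G_J$, so $X_J$ is
connected.

By \cref{lemma:basic}(3) the number of vertices of $X_J$ depends only on $s=|J|$. We denote
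it by $D_s$. For $s\geqslant2$ the $1$-skeleton of $X_J$ is $D_{s-1}$-regular by
\eqref{eqn:links}, and so
\begin{equation}\label{eqn:degrees}
 p=D_1<D_2<\dots<D_{d+1}.
\end{equation}

\subsection{Short cycles and hyperbolicity}

A simplicial complex is \emph{$k$-large} if it is flag and its $1$-skeleton has no induced
cycle of length $L$ with $4\leqslant L<k$. Links in a flag complex are full subcomplexes,
so links in a $k$-large complex are $k$-large.

\begin{proposition}\label{proposition:large}
The complex $X$ is $(m+1)$-large.
\end{proposition}

\begin{proof}
We prove by induction on $s$ that pairwise adjacent vertices $v_0,\dots,v_s$ span a
simplex. By the inductive hypothesis we may translate them so that $v_a=H_{i_a}$ for $a<s$.
Write $v_s=gH_j$. Since $r_i(H_j)\subseteq H_j$, each $r_i$ induces a self-map of $G/H_j$.
For $a<s$ the coset $v_s$ contains an element of $H_{i_a}$, so it is fixed by $r_{i_a}$. It
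is therefore fixed by $r=r_{i_0}\cdots r_{i_{s-1}}$. The element $r(g)$ then lies in all of
$v_0,\dots,v_s$. Hence $X$ is flag.

Suppose that $v_1,\dots,v_L$ is an induced cycle with $4\leqslant L\leqslant m$, indexed
modulo $L$. Let $i_j$ be the type of $v_j$. Choose $g_j\in v_j\cap v_{j+1}$ and put
$h_j=g_{j-1}^{-1}g_j$. Then $h_j\in H_{i_j}$ and $h_1\cdots h_L=1$. The vertices
\[
 v_{j-1}=g_{j-1}H_{i_{j-1}}\quad\text{and}\quad v_{j+1}=g_jH_{i_{j+1}}
\]
are distinct and non-adjacent, so they are disjoint cosets. This says that
$h_j\notin H_{i_{j-1}}H_{i_{j+1}}$, contradicting \cref{proposition:grafting}.
\end{proof}

We use the following results of Januszkiewicz and \'Swi\k{a}tkowski.

\begin{theorem}[{\cite[Theorems 2.1, 4.1 and 14.1]{JS}}]\label{theorem:JS}
Let $Y$ be a connected, simply connected simplicial complex of dimension $d$ in which all
links are $k$-large. If $k\geqslant7$, then $Y$ is contractible and its $1$-skeleton is
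Gromov hyperbolic. If $k$ exceeds a constant depending only on $d$, then $Y$ is $\CAT(-1)$
when its simplices are given the metric of regular hyperbolic simplices with unit sides.
\end{theorem}

\begin{corollary}\label{corollary:hyperbolic}
The complex $X$ is aspherical and $\Gamma=\pi_1(X)$ is a torsion-free hyperbolic group. If
$m$ is sufficiently large in terms of $d$, then $X$ is locally $\CAT(-1)$. If $p>d+1$, then
$H^d(\Gamma,\RR)\neq0$ and $\Gamma$ has cohomological dimension $d$.
\end{corollary}

\begin{proof}
The universal cover of $X$ has the same links as $X$, so \cref{theorem:JS} applies to it
with $k=m+1\geqslant7$. Hence $X$ is a finite classifying complex for $\Gamma$, and
$\Gamma$ is torsion-free and hyperbolic. The complex $X$ has $|G|$ simplices of dimension
$d$ and $(d+1)|G|/p$ simplices of dimension $d-1$. For $p>d+1$ the last coboundary map
therefore cannot be surjective.
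\end{proof}

\section{Sums of squares for the higher Laplacians}\label{section:SoS}

Let $Z$ be a finite simplicial complex and let $\widetilde Z\to Z$ be a regular covering
with deck group $\Lambda$, possibly trivial. Choose an oriented lift of each simplex of
$Z$. For a unitary representation $\pi$ of $\Lambda$ on $\mathcal H$, this identifies the
equivariant alternating $k$-cochains on $\widetilde Z$ with $\mathcal H^{n_k}$, where $n_k$
is the number of $k$-simplices of $Z$. The coboundary map is then $\pi(\delta_k)$ for a
matrix $\delta_k$ over $\ZZ\Lambda$ which does not depend on $\pi$.

A \emph{sum of squares} in $\Mat_n(\RR\Lambda)$ is a finite sum $\sum M_i^*M_i$ with
$M_i\in\Mat_n(\RR\Lambda)$. If $B$ is any matrix over $\RR\Lambda$ with $n$ columns, then
$B^*B$ is a sum of squares: take for $M_i$ the $i$-th row of $B$ padded with zero rows.

The following is Garland's inequality \cite{Garland,BSw}. We include the proof because it
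exhibits the squares.

\begin{lemma}\label{lemma:Garland}
Let $k\geqslant1$. Suppose that for every $(k-1)$-simplex of $Z$ the $1$-skeleton $Y$ of
its link is $D$-regular, has $D'$ vertices and satisfies $\mu(Y)\leqslant\mu$. Then
\begin{equation}\label{eqn:Garland}
 \delta_k^*\delta_k+(1-\mu)\frac{D}{D'}\,\delta_{k-1}\delta_{k-1}^*
 -D\bigl(1-(k+1)\mu\bigr)\Id
\end{equation}
is a sum of squares in $\Mat_{n_k}(\RR\Lambda)$.
\end{lemma}

\begin{proof}
Let $\tau$ range over the chosen lifts of the $(k-1)$-simplices, and let $Y_\tau$ be the
$1$-skeleton of the link of $\tau$. The quadratic form
\[
 Q_\tau(f)=\sum_{\{u,v\}\text{ edge of }Y_\tau}\|f(u)-f(v)\|^2
 -D(1-\mu)\Bigl(\sum_u\|f(u)\|^2-\frac1{D'}\Bigl\|\sum_uf(u)\Bigr\|^2\Bigr)
\]
is given by a real symmetric matrix. This matrix is positive semi-definite because
$\mu(Y_\tau)\leqslant\mu$, so it has the form $B_\tau^*B_\tau$ with $B_\tau$ real.

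For an equivariant $k$-cochain $\varphi$ put $\varphi_\tau(u)=\varphi(u,\tau)$. Then
$\varphi_\tau=\pi(L_\tau)\varphi$ for a matrix $L_\tau$ over $\ZZ\Lambda$, and
\[
 \sum_\tau\sum_u\|\varphi_\tau(u)\|^2=(k+1)\|\varphi\|^2,\qquad
 \sum_u\varphi_\tau(u)=\bigl(\pi(\delta_{k-1}^*)\varphi\bigr)(\tau).
\]
Let $a_0,\dots,a_{k+1}$ be the values of $\varphi$ on the faces of a $(k+1)$-simplex, taken
with the boundary orientation. We have
\[
 \Bigl\|\sum_ia_i\Bigr\|^2=\sum_{i<j}\|a_i+a_j\|^2-k\sum_i\|a_i\|^2 .
\]
Here $a_i+a_j=\pm(\varphi(u,\tau')-\varphi(v,\tau'))$, where $\tau'$ is the intersection of
the two faces and $u,v$ are the remaining vertices. Each $k$-simplex is a face of exactly
$D$ simplices of dimension $k+1$. Summing over the orbits of $(k+1)$-simplices gives
\[
 \|\pi(\delta_k)\varphi\|^2
 =\sum_\tau\sum_{\{u,v\}}\|\varphi_\tau(u)-\varphi_\tau(v)\|^2-kD\|\varphi\|^2 .
\]
These identities show that the quadratic form of \eqref{eqn:Garland} in the representation
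$\pi$ is $\sum_\tau Q_\tau(\varphi_\tau)$. Taking for $\pi$ the regular representation,
which is faithful on $\RR\Lambda$, we conclude that \eqref{eqn:Garland} equals
$\sum_\tau(B_\tau L_\tau)^*(B_\tau L_\tau)$.
\end{proof}

\subsection{Spectra of the links}

For a subgroup $A$ of a finite group with a unitary representation, let $P_A$ be the
orthogonal projection onto the $A$-invariant vectors. Estimates of the following kind, and
the tensor square argument for them, go back to Ershov and Jaikin-Zapirain \cite{EJ}.

\begin{lemma}\label{lemma:angle}
Let $Q$ be a finite $p$-group of class at most $c$, generated by subgroups $A$ and $B$. In
every finite-dimensional unitary representation of $Q$ without non-zero invariant vectors,
\[
 \|P_AP_B\|\leqslant 2p^{-1/2^{c-1}} .
\]
\end{lemma}

\begin{proof}
Let $\varepsilon_c$ be the supremum of $\|P_AP_B\|$ over all such data. It is enough to
consider non-trivial irreducible representations $V$. If $\dim V=1$, then $P_A=0$ or
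$P_B=0$. In particular, $\varepsilon_1=0$.

Otherwise $\dim V\geqslant p$. By Schur's lemma, $V\otimes\overline V$ is the direct sum of
a line of invariant vectors and a representation $W$ without invariant vectors, and the
centre of $Q$ acts trivially on it. Let $u,w\in V$ be unit vectors fixed by $A$ and $B$,
respectively. The components of $u\otimes\bar u$ and $w\otimes\bar w$ in the invariant line
have norm $(\dim V)^{-1/2}$. Their components in $W$ have norm at most $1$ and are fixed by
$A$ and $B$, respectively. Hence
\[
 |\langle u,w\rangle|^2=\langle u\otimes\bar u,w\otimes\bar w\rangle
 \leqslant\frac1p+\varepsilon_{c-1}.
\]
So $\varepsilon_c^2\leqslant p^{-1}+\varepsilon_{c-1}$, and the bound follows by induction.
\end{proof}

\begin{proposition}\label{proposition:links}
Let $a\geqslant3d$ and $p\geqslant(2a)^{2^{m-1}}$. For every $J\subseteq I$ with
$|J|\geqslant2$, the $1$-skeleton $Y_J$ of $X_J$ satisfies
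\[
 \mu(Y_J)\leqslant\frac1{a-|J|+2}\leqslant\frac1{a-d}.
\]
\end{proposition}

\begin{proof}
Let first $J=\{i,j\}$. The graph $Y_J$ is bipartite and $p$-regular, with edge set $G_J$.
Functions on its two sides are the functions on $G_J$ that are right-invariant under
$G_{\{i\}}$ and under $G_{\{j\}}$. The normalized adjacency operator acts between these two
spaces by orthogonal projection. Thus $\mu(Y_J)$ is at most the norm of
$P_{G_{\{i\}}}P_{G_{\{j\}}}$ on the orthogonal complement of the constants in the right
regular representation. By \cref{lemma:basic}(4) the class of $G_J$ is at most $c_2=m$,
whatever the value of $p$. So \cref{lemma:angle} gives $\mu(Y_J)\leqslant1/a$.

For $s=|J|\geqslant3$ we use Oppenheim's descent argument \cite{Oppenheim}. By induction
and \eqref{eqn:links}, \cref{lemma:Garland} applies to $Z=X_J$ with $\Lambda$ trivial,
$k=1$, $D'=D_{s-1}$ and $\mu=1/(a-s+3)$. Let $f$ be an eigenfunction of the normalized
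adjacency operator of $Y_J$ that is orthogonal to the constants, with eigenvalue $\nu$. As
$Y_J$ is connected, $\varphi=\delta_0f$ is non-zero. Since $Y_J$ is $D'$-regular,
\[
 \delta_1\varphi=0,\qquad\|\delta_0^*\varphi\|^2=D'(1-\nu)\|\varphi\|^2 .
\]
Evaluating \eqref{eqn:Garland} on $\varphi$ gives $(1-\mu)(1-\nu)\geqslant1-2\mu$. That is,
$\nu\leqslant\mu/(1-\mu)=1/(a-s+2)$.
\end{proof}

\subsection{The examples}

We now take $Z=X$ with its universal covering, so that $\Lambda=\Gamma$.

\begin{corollary}\label{corollary:SoS}
Let $p\geqslant(6d)^{2^{m-1}}$ and $1\leqslant k\leqslant d-1$. Then
\[
 \Delta_k-\frac p2\,\Id
\]
is a sum of squares in $\Mat_{n_k}(\RR\Gamma)$.
\end{corollary}

\begin{proof}
The link of a $(k-1)$-simplex of $X$ is isomorphic to some $X_J$ with
$|J|=d+1-k\geqslant2$. By \cref{proposition:links} with $a=3d$, \cref{lemma:Garland}
applies with $\mu=1/(2d)$, $D=D_{d-k}$ and $D'=D_{d+1-k}$. The difference between
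$\Delta_k-\frac p2\Id$ and \eqref{eqn:Garland} is
\[
 \Bigl(1-(1-\mu)\frac D{D'}\Bigr)\delta_{k-1}\delta_{k-1}^*
 +\Bigl(D\bigl(1-(k+1)\mu\bigr)-\frac p2\Bigr)\Id .
\]
We have $(k+1)\mu\leqslant1/2$, and $p\leqslant D<D'$ by \eqref{eqn:degrees}. So both
coefficients are non-negative.
\end{proof}

\begin{proof}[Proof of \cref{theorem:main}]
Take $m=6$ and $p\geqslant(6d)^{32}$. For the locally $\CAT(-1)$ examples take instead $m$
sufficiently large in terms of $d$, and $p\geqslant(6d)^{2^{m-1}}$. In view of
\cref{corollary:hyperbolic,corollary:SoS}, it remains to deduce the vanishing.

Let $\pi$ be a unitary representation of $\Gamma$ and let $1\leqslant k\leqslant d-1$. We
omit $\pi$ from the notation. The operator $\Delta_k$ is bounded below by $p/2$, so it is
invertible. Given a $k$-cocycle $\varphi$, write
\[
 \varphi=\Delta_k\psi=\delta_k^*\delta_k\psi+\delta_{k-1}\delta_{k-1}^*\psi .
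\]
The first summand is a difference of cocycles and is orthogonal to all cocycles, so it is
zero. Thus $\varphi$ is a coboundary. Since $X$ is aspherical, $H^k(\Gamma,\pi)=0$.
\end{proof}

\begin{proof}[Proof of \cref{theorem:expanders}]
Fix $a\geqslant3d$ with $1/(a-d)\leqslant\varepsilon$ and a prime
$p\geqslant(2a)^{2^{m-1}}$, and let $N$ vary. By
\cref{proposition:large,proposition:links} and \eqref{eqn:links}, the resulting complexes
have the stated cycle and eigenvalue properties. The groups $G_J$ with $J\neq I$ are
determined by the admissible trees with labels in $J$, which do not depend on $N$. So the
vertex degree $D_d$ does not depend on $N$ either.

Finally, for $1\leqslant n\leqslant N$ let $w_n$ consist of the first $n$ letters of the
periodic word
\[
 x_0(1)x_1(1)\cdots x_d(1)\,x_0(1)x_1(1)\cdots .
\]
Let $P_n$ be the path with the same sequence of labels as $w_n$, rooted at its last vertex.
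A subpath with exactly $s\leqslant d$ different labels has $s\leqslant c_s$ vertices, so
$P_n$ is admissible. We have $P_n(w_n)=1$, and $P_n(w_{n'})=0$ for $n'<n$. Therefore
$|G|\geqslant N$, and the family is infinite.
\end{proof}

\begin{remark}\normalfont
We have not tried to optimize the lower bound on $p$. We do not know whether the groups
$\Gamma$ are residually finite.
\end{remark}

\end{document}
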